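\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\sch}[1]{\langle #1 \rangle}
\newcommand{\adj}{\operatorname{adj}}
\title{Dividing curves with at most five empty ovals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In its refined form, Hilbert's sixteenth problem asks for the rigid isotopy classes of non-singular real plane curves of degree $m$. The full answer is known only for $m \leq 6$. We give it in every degree for the dividing curves with at most five empty ovals. Such a curve is hyperbolic or has exactly four empty ovals, and it is determined up to rigid isotopy by its degree and its real scheme. The classes with four empty ovals correspond to the partitions of $m$ into four parts. This extends Nuij's theorem from pencils of lines to pencils of conics. The proof rests on a property of all dividing curves, $M$-curves included: when a suitable Hermitian determinantal representation is deformed generically, the first degeneration can only be the contraction of an empty oval.
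\end{abstract}

\section{Introduction}

\subsection{Real schemes and rigid isotopy}

Hilbert's sixteenth problem asks how the components of a real plane algebraic curve may be arranged. Let $A$ be a non-singular real curve of degree $m$, with real part $\R A \subset \R P^2$ and complex part $\C A \subset \C P^2$. The set $\R A$ consists of ovals and, for odd $m$, of one pseudo-line $\J$. Its isotopy type is the {\em real scheme\/} of $A$, which we write in Viro's notation \cite{vi}. An oval is {\em empty\/} if it surrounds no other oval. A {\em nest of depth $e$\/} is a sequence of $e$ ovals, each inside the preceding one; the word has another meaning in \cite{flt1}. Two curves are {\em rigidly isotopic\/} if they are joined by a path of non-singular real curves of degree $m$.

The curve $A$ is {\em dividing\/} if $\C A \setminus \R A$ has two components. Each of these halves induces on $\R A$ a {\em complex orientation\/} \cite{ro}. All $M$-curves are dividing. So are the {\em hyperbolic\/} curves, which have a nest of depth $\lfloor m/2 \rfloor$.

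A usual way of studying a dividing curve is to choose points inside a few empty ovals, and to compare the complex orientation with the lines and conics through these points. In this way Fiedler-Le Touz\'e \cite{flt1}, \cite{flt3} restricted the real schemes, the complex orientations and the rigid isotopy types of the $M$-curves of degree 9 with three non-empty ovals. Such arguments give necessary conditions. They do not show that two curves are rigidly isotopic, and on this question much less is known. Nikulin \cite{ni} classified the sextics by means of K3 surfaces. In degree 7, the real scheme and the complex orientation no longer determine the rigid isotopy class \cite{ma}, \cite{fi}. In arbitrary degree, the classical result is the following one \cite{nu}.

\begin{description}
\item[Nuij's theorem:] {\em The hyperbolic curves of degree $m$ form a single rigid isotopy class.}
\end{description}

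A pencil of curves is {\em totally real\/} with respect to $A$ if its real members cut $\C A$ only at real points. The hyperbolic curves are those having a totally real pencil of lines based outside of the curve. For pencils of higher degree, see \cite{ro}, \cite{ga}, \cite{flt2}. We know of no published analogue of Nuij's theorem for conics, even for four nests of depth $e$ in degree $4e$, $e \geq 2$.

\subsection{Results}

Let $n = (n_1, n_2, n_3, n_4)$ be a partition of $m$, with $n_1 \geq n_2 \geq n_3 \geq n_4 \geq 1$. Let $S(n)$ be the real scheme formed by:
\begin{itemize}
\item a central nest of depth $\lfloor m/2 \rfloor - n_4$, and $\J$ if $m$ is odd;
\item three nests of depth $n_4$, which surround no other oval. The $i$-th of them lies inside exactly $\lfloor |m - 2n_i - 2n_4|/2 \rfloor$ ovals of the central nest.
\end{itemize}

\begin{theorem}
A dividing curve of degree $m$ with at most five empty ovals is hyperbolic, or has real scheme $S(n)$ for a unique partition $n$ of $m$ into four parts. For each such $n$, the dividing curves of degree $m$ with real scheme $S(n)$ form exactly one rigid isotopy class.
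\end{theorem}

Thus no dividing curve has exactly two, three or five empty ovals, and the number of classes with four empty ovals is asymptotic to $m^3/144$. For $m = 4, 5, 6$ one recovers the known schemes $\sch{4}$, $\sch{\J \amalg 4}$, $\sch{1\sch{4}}$ and $\sch{2 \amalg 1\sch{2}}$. For $m = 9$ there are six classes:

\begin{center}
\begin{tabular}{c l}
$n$ & $S(n)$\\
$(6,1,1,1)$ & $\sch{\J \amalg 1\sch{1\sch{4}}}$\\
$(5,2,1,1)$ & $\sch{\J \amalg 1\sch{2 \amalg 1\sch{2}}}$\\
$(4,3,1,1)$ & $\sch{\J \amalg 2 \amalg 1\sch{1\sch{2}}}$\\
$(4,2,2,1)$ & $\sch{\J \amalg 1 \amalg 1\sch{2 \amalg 1\sch{1}}}$\\
$(3,3,2,1)$ & $\sch{\J \amalg 2 \amalg 1\sch{1 \amalg 1\sch{1}}}$\\
$(3,2,2,2)$ & $\sch{\J \amalg 1\sch{1} \amalg 1\sch{1} \amalg 1\sch{1} \amalg 1\sch{1}}$
\end{tabular}
\end{center}

The next two theorems allow any number of ovals. Call an empty oval of $A$ {\em vanishing\/} if it shrinks to an isolated real point along some path of real curves $A_t$, $t \in [0,1]$, where $A_0 = A$, the curve $A_t$ is non-singular for $t < 1$, and $A_1$ has only ordinary double points.

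\begin{theorem}
Let $A$ be a dividing curve with at least five empty ovals.
\begin{enumerate}
\item Given any five empty ovals of $A$, there is a sixth one which is vanishing.
\item No non-singular conic passes through the interiors of all the empty ovals.
\end{enumerate}
\end{theorem}

The schemes of Theorem 1 have at most $m$ ovals. Hence every $M$-curve of degree $m \geq 5$ has at least six vanishing ovals.

Let $\HH$ be the real vector space of matrices $M(x) = x_0M_0 + x_1M_1 + x_2M_2$, where the $M_i$ are Hermitian of size $m$. Let $A_M$ be the real curve $\det M = 0$. We say that $M$ is {\em smooth\/} if $A_M$ is non-singular. Every dividing curve is $A_M$ for a matrix $M$ which is {\em adapted\/} to the complex orientation (Definition 1 and Lemma 2).

\begin{theorem}
Let $m \geq 3$, let $M$ be adapted, and let $P \subset \R P^2 \setminus \R A_M$ be a finite set which meets the interior of every vanishing oval. Let $\Omega$ be the connected component containing $M$ of the set
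\[ \HH_P = \{ M' \in \HH : \det M' \mbox{ has no zero in } P \}. \]
Then every smooth matrix of $\Omega$ is joined to $M$ by a path of smooth matrices of $\Omega$.
\end{theorem}

In short, ovals can be neither created nor merged as long as no empty oval disappears. The set $\HH_P$ is much simpler than the complement of the discriminant. When $P$ lies on a conic, we show that each of its components contains a diagonal matrix, that is, an arrangement of lines. Theorems 1 and 2 are deduced from this. We do not control the components of $\HH_P$ for six or more general points. In particular, no new $M$-scheme is excluded or constructed here.

The Hermitian representations of real curves were described by Vinnikov \cite{vin}, and Lemma 2 is essentially contained in his work. Their signature was used, for symmetric matrices, by Degtyarev, Itenberg and Kharlamov \cite{dik}. That a dividing curve cannot gain an oval goes back to Klein, see \cite{vi}. The factorization in Lemma 6 belongs to the spectral theory of matrix polynomials \cite{glr}. Unlike those of \cite{flt1}, our arguments apply only to algebraic curves; for pseudo-holomorphic curves, the possible complex orientations are known to be different \cite{or}.

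\section{First properties of Hermitian matrices}

The dividing curves of degree 1 and 2 are hyperbolic, so we assume $m \geq 3$.

\subsection{The signature}

Let $S^2$ be the oriented sphere of rays in $\R^3$, and let $\tilde A \subset S^2$ be the preimage of $\R A$. For $x \in S^2 \setminus \tilde A_M$, let $\sigma_M(x)$ be the signature of $M(x)$. One has $\sigma_M(-x) = -\sigma_M(x)$ and $\sigma_M \equiv m \bmod 2$.

Since $d(\det M) = \operatorname{tr}(\adj M \cdot dM)$, a smooth matrix has corank 1 along $A_M$, and $\sigma_M$ jumps by $\pm 2$ across $\tilde A_M$. If $M$ is smooth and definite at some point, then all the real lines through this point cut $A_M$ only at real points, so $A_M$ is hyperbolic. The smooth matrices form a dense open subset of $\HH$, because they form a Zariski open set, which is not empty by Lemma 2.

Let $D = \operatorname{diag}(\ell_1, \dots, \ell_m)$, where the $\ell_i$ are real linear forms. Orient each great circle $\ell_i = 0$ so that $\ell_i > 0$ on its left. A convex polygon of $S^2$ bounded by some of these circles is {\em coherent\/} if the forms defining its sides all have the same sign on it.

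\begin{lemma}
Assume that no three of the lines $\ell_i = 0$ are concurrent. Let $M$ be smooth and close enough to $D$. Then $\R A_M$ is the oriented smoothing of the union of the lines, and $A_M$ is dividing. If three of the lines bound a coherent triangle, then a small neighbourhood of this triangle contains an empty oval of $A_M$, together with its interior.
\end{lemma}

{\em Proof\/}
Around a crossing, $\sigma_D$ takes successive values $c+2, c, c-2, c$. The perturbation joins two opposite sectors, and these must have the same signature. This is the oriented smoothing.

Each oriented real line bounds one half of its complexification. Two lines meet only at a real point, where the oriented smoothing attaches the two chosen halves to each other, and likewise the two conjugate halves. Hence $A_M$ is dividing, see \cite{fi}, \cite{ma}.

When a line cuts a coherent polygon, one of the two pieces is coherent. So a coherent triangle contains a coherent cell of the whole arrangement. This cell is cut off by the smoothing at each of its vertices, and gives an empty oval. $\Box$

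\subsection{Complex orientations}

\begin{definition}
A smooth matrix $M$ is {\em adapted\/} if $A_M$ is dividing and if, for one of the two complex orientations, $\sigma_M$ increases whenever one crosses $\tilde A_M$ from right to left.
\end{definition}

This property is preserved along any path of smooth matrices.

\begin{lemma}
Every dividing curve $A$ is $A_M$ for an adapted matrix $M$.
\end{lemma}

{\em Proof\/}
Let $F = 0$ be an equation of $A$, let $g$ be its genus, and let $\C A_+$ be a half. On the cone $F = 0$, the form $\eta = \det(x, dx, y)/dF_x(y)$ does not depend on the vector $y$. It has no zeros and is homogeneous of degree $3-m$. It orients $\tilde A$ so that $F > 0$ on the left.

Compare this orientation with the complex one. This gives a locally constant sign on $\tilde A$, which is multiplied by $(-1)^{m-3}$ under the antipodal map. By the Stone-Weierstrass theorem, it is the sign of a real form $G$ of some degree $m-3+2j$. Put
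\[ \kappa = G/(x_0^2 + x_1^2 + x_2^2)^j, \qquad \varphi = \kappa\eta. \]
Then $\varphi$ is a real meromorphic 1-form on $\C A$. It has no real zeros or poles, and it defines the complex orientation. Its divisor is $B + \bar B$, with $B$ supported in $\C A_+$ and of degree $g-1$.

Let $f$ be a meromorphic function with poles bounded by $B$, and let $\bar f$ be the conjugate meromorphic function. The form $f \bar f \varphi$ is holomorphic, so $\int_{\R A} |f|^2 \varphi = 0$ by Stokes' formula on $\C A_+$. Thus $f = 0$, and $h^0(B) = 0$.

By \cite[Proposition 3.1]{be}, if $B$ has degree $g-1$ and $h^0(B) = 0$, then $\mathcal{L} = \mathcal{O}_A(B)(1)$ has a resolution
\[ 0 \to \mathcal{O}_{\C P^2}(-1)^m \to \mathcal{O}_{\C P^2}^m \to \mathcal{L} \to 0 \]
whose matrix has determinant $F$. Let $N$ be the transpose of this matrix. We have $Ns = 0$ on $\C A$, where the entries of the column $s$ form a basis of $H^0(\mathcal{L})$ and have no common zero.

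On $\C A$ we can therefore write $\adj N = s \, u$, where $u$ is a row of sections of $\mathcal{L}^{-1}(m-1)$. The entries of $u/\kappa$ are sections of $\mathcal{O}_A(\bar B)(1)$. Hence $u = \kappa s^* C$, where $s^*$ is the row of conjugate sections and $C$ is a constant matrix. If $Cv = 0$, then $(\adj N)v$ vanishes on $\C A$. It has degree $m-1$, so it vanishes identically, and $v = 0$. Thus $C$ is invertible.

Put $E = (\adj N)C^{-1}$ and $M = CN$. Then $EM = FI$, and $E = \kappa s s^*$ on $\C A$. As $E$ has degree $m-1$, it has Hermitian coefficients. So does $M$, and $A_M = A$. Differentiate $EM = FI$ at $x \in \tilde A$ in a direction $y$, and apply the result to $s$. One gets
\[ \kappa \, s^* M(y) s = dF_x(y). \]
The eigenvalue of $M$ that vanishes at $x$ has derivative $s^*M(y)s/|s|^2$. So $\sigma_M$ increases towards the side where $\kappa F > 0$. This is the left side for the orientation $\varphi$. $\Box$

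\subsection{Sums of Hermitian matrices}

We write spectra in decreasing order, and use two known facts about $r$-tuples of Hermitian matrices with sum zero.

\begin{description}
\item[Convexity \cite{kl}, \cite{fu}:] {\em The $r$-tuples of spectra of such matrices form a convex cone.}
\item[Connectedness \cite{ki}, \cite{lmtw}:] {\em The $r$-tuples with sum zero and given spectra form a connected set, if there are any.}
\end{description}

The second fact is the connectedness of the zero level of the moment map, for the action of $U(m)$ on a product of coadjoint orbits.

\begin{lemma}
Let $K$ be a convex set of $r$-tuples of spectra. The $r$-tuples of Hermitian matrices with sum zero and spectra in $K$ form a connected set, if there are any.
\end{lemma}

{\em Proof\/}
Taking spectra is a proper map from this set onto a convex set, and its fibres are connected. $\Box$

\medskip
Note that being invertible with a given signature is a convex condition on the ordered spectrum.

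\section{Deformations of a dividing curve}

Call $M \in \HH$ {\em nodal\/} if $A_M$ is singular, and each singular point is a real ordinary double point at which $M$ has corank 1.

\begin{lemma}
The matrices that are neither smooth nor nodal form a semi-algebraic subset of $\HH$ of codimension at least 2.
\end{lemma}

{\em Proof\/}
All dimensions are real. Assume that $M(x)$ has corank 1, with $M(x)v = 0$ and $w^*M(x) = 0$. Then $x$ is singular if and only if $w^*M_iv = 0$ for $i = 0, 1, 2$.

Fix first a real point, say $x = (1:0:0)$. It depends on two parameters, so we need four conditions. Corank at least 2 has codimension 4 among Hermitian matrices. Corank 1 is one condition; in a suitable basis $M_0 = 0 \oplus H$, with $H$ invertible. The point is singular if the upper left entries of $M_1$ and $M_2$ vanish, which gives two more conditions. Let $b_1, b_2$ be the remaining parts of their first columns. The quadratic part of $\det M$ at $x$ is
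\[ -\det H \cdot (x_1b_1 + x_2b_2)^* H^{-1} (x_1b_1 + x_2b_2). \]
It is non-degenerate when $b_2 = ib_1$ and $b_1^*H^{-1}b_1 \neq 0$. So its degeneracy is a fourth condition.

Fix now a non-real point, say $x = (1:i:0)$. It depends on four parameters, so we need six conditions. The matrix $Z = M_0 + iM_1$ is an arbitrary complex matrix, so corank at least 2 has codimension 8. Let the corank be 1. If $v$ and $w$ are independent, a singular point requires $\det Z = 0$, $v^*Zw = 0$ and $w^*M_2v = 0$. For fixed $v$ and $w$, the last two are non-trivial complex conditions, on $Z$ and on $M_2$ respectively. This gives six real conditions. If $v$ and $w$ are proportional, a singular point requires $M_0v = M_1v = 0$ and $v^*M_2v = 0$. Letting $v$ vary, we get codimension $2(2m-1) + 1 - (2m-2) = 2m+1 > 6$. $\Box$

\medskip
{\em Proof of Theorem 3\/}
The set $\Omega$ is open and connected. By Lemma 4, any smooth matrix of $\Omega$ is joined to $M$ by a path $M^t$ in $\Omega$ whose members are all smooth or nodal. Assume that some member is nodal, and let $t_0$ be the first such time. For $t < t_0$, the matrix $M^t$ is adapted. Denote its curve by $A_t$.

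Let $x$ be a double point of $A_{t_0}$; it is not in $P$. Choose a small conjugation invariant ball $U$ around $x$, disjoint from $P$, and let $t < t_0$ be close to $t_0$. Then $\C A_t \cap U$ is an annulus. In suitable real local coordinates, its equation is $u^2 + v^2 = c$ or $uv = c$, with $c \neq 0$ small. There are three cases.

\begin{enumerate}
\item
$u^2 + v^2 = c$, with $c < 0$. The annulus is connected, invariant under conjugation, and has no real point. This is impossible, since $A_t$ is dividing.
\item
$u^2 + v^2 = c$, with $c > 0$. An oval of $A_M$ shrinks to $x$, so it is vanishing and surrounds a point of $P$. No curve of the path meets $P$, so the corresponding oval of $A_t$ still surrounds this point. This is impossible, since $U \cap P = \emptyset$.
\item
$uv = c$, say with $c > 0$. The parts $\operatorname{Im} u > 0$ and $\operatorname{Im} u < 0$ of the annulus lie in different halves of $\C A_t$. So a complex orientation directs both real arcs towards increasing $u$. The diagonal $u = v$ crosses both arcs from the same side. As $M^t$ is adapted, its signature changes by 4 along the diagonal. But $M^{t_0}(x)$ has corank 1, so only one eigenvalue can change sign near $x$. This is a contradiction.
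\end{enumerate}

Hence all the matrices $M^t$ are smooth. $\Box$

\section{Lemmas using an auxiliary conic}

Let $P$ be a non-empty finite set of real points of a non-singular real conic $C_2$. Choose coordinates in which $C_2$ is parametrized by $x(t) = (1, t, t^2)$, and the point $x(\infty) = (0,0,1)$ is in $P$. This parametrization lifts $\R C_2$ to a closed loop of $S^2$.

We identify $M \in \HH$ with the polynomial $M(t) = M_0 + tM_1 + t^2M_2$. For $M \in \HH_P$, the matrix $M_2$ is invertible. The {\em profile\/} of $M$ is the step function $t \mapsto \sigma_M(x(t))$. It has the same value near $+\infty$ and $-\infty$.

\begin{definition}
A matrix $M \in \HH_P$ is {\em maximal\/} if $\det M(t)$ has $2m$ distinct real roots.
\end{definition}

\begin{lemma}
Every component of $\HH_P$ contains a maximal matrix.
\end{lemma}

{\em Proof\/}
The matrices whose determinant has simple roots are dense. Choose one of them in the given component, with the greatest possible number of real roots. Assume that it has a non-real root $z$.

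A congruence $M \mapsto g^*Mg$ does not change the component, because $GL_m(\C)$ is connected. So we may assume that the first column of $M(z)$ vanishes. The upper left entry is a real polynomial, hence for real $t$
\[ M(t) = \begin{pmatrix} c\,(t-z)(t-\bar z) & (t - \bar z)\, r(t)^* \\ (t-z)\, r(t) & K(t) \end{pmatrix}, \]
with $c$ real and $r$ of degree at most 1. One has $\det M(t) = (t-z)(t-\bar z)\Delta(t)$, where $\Delta$ depends only on $c$, $r$ and $K$. After a small change of $K$, the polynomial $\det K$ is not zero.

Keep $c$, $r$, $K$ fixed, and move $z$ inside its half-plane to a real point $a$ which is not in $P$ and is not a root of $\Delta \det K$. The matrix remains in $\HH_P$. Then add a small real number $\varepsilon$ to the upper left entry. The determinant becomes $(t-a)^2\Delta + \varepsilon \det K$. For one sign of $\varepsilon$, its roots are simple and two more of them are real. This is a contradiction. $\Box$

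\begin{lemma}
Two maximal matrices with the same profile lie in the same component of $\HH_P$.
\end{lemma}

{\em Proof\/}
Let $M$ be maximal. Its profile jumps up at $m$ points $a_i$, and down at $m$ points $b_i$. At a simple root, with kernel vector $v$, the residue of $M(t)^{-1}$ is $vv^*/(v^*M'(t)v)$. Therefore
\[ M(t)^{-1} = \sum_i \frac{R_i^+}{t - a_i} - \sum_i \frac{R_i^-}{t - b_i}, \]
where the $R_i^\pm$ are positive semi-definite of rank 1.

At infinity, $M(t)^{-1} = M_2^{-1}t^{-2} + O(t^{-3})$. Hence $\sum R_i^+ = \sum R_i^-$. This matrix is positive definite, since a vector of its kernel would be killed by all the $R_i^\pm$, and so by $M(t)^{-1}$. After a congruence it is the identity. Each of the two families $(R_i^\pm)$ then consists of the projections onto the vectors of an orthonormal basis.

Put $T_+ = \sum a_iR_i^+$ and $T_- = \sum b_iR_i^-$. We get $T_+ - T_- = M_2^{-1}$ and
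\[ M(t)^{-1} = (t - T_+)^{-1} - (t - T_-)^{-1}, \]
\[ M(t) = (t - T_-)(T_+ - T_-)^{-1}(t - T_+). \]
Conversely, let $T_+, T_-$ be any Hermitian matrices with spectra $(a_i)$, $(b_i)$ and with invertible difference. The second formula defines a quadratic polynomial. It is Hermitian by the first formula, and its determinant has the roots $a_i$, $b_i$. So it belongs to $\HH_P$.

The profile prescribes the spectra of $T_\pm$ and the signature of $T_+ - T_-$. By Lemma 3, applied to the triples $(T_+, -T_-, T_- - T_+)$, the pairs with these data form a connected set. $\Box$

\begin{lemma}
Let $\tau$ be a step function on $\R$ with $2k$ jumps, each equal to $\pm 2$. Assume that $|\tau| \leq k$ and $\tau(-\infty) = \tau(+\infty) \equiv k \bmod 2$. Then $\tau$ is the profile of a diagonal matrix of size $k$, whose entries have as roots the $2k$ points of jump.
\end{lemma}

{\em Proof\/}
Write $\tau(+\infty) = p - q$, with $p + q = k$. Let $\tau$ jump up at $a_1 > \dots > a_k$, and down at $b_1 > \dots > b_k$. The inequality $|\tau| \leq k$ means that
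\[ -q \leq \#\{i : a_i > t\} - \#\{i : b_i > t\} \leq p \]
for all $t$. Thus $a_i > b_{i+q}$ for $i \leq p$, and $b_j > a_{j+p}$ for $j \leq q$. Take the entries $(t - a_i)(t - b_{i+q})$ and $-(t - b_j)(t - a_{j+p})$. $\Box$

\medskip
By Lemmas 5, 6 and 7, every component of $\HH_P$ contains a maximal diagonal matrix.

\section{Curves with five empty ovals or more}

Let $A = A_M$, with $M$ adapted. In this section, $P$ consists of $N \geq 5$ points of a non-singular conic, lying inside $N$ distinct empty ovals. We assume that all the vanishing ovals are among these $N$, and we define $\Omega$ as in Theorem 3.

By Theorem 3, the points of $P$ lie inside distinct empty ovals for every smooth matrix of $\Omega$. Lift them to $S^2$ as in Section 4. Call a point of $P$ a {\em maximum\/} or a {\em minimum\/} according to whether the signature inside its oval is greater or smaller than just outside. Again by Theorem 3, this does not depend on the smooth matrix of $\Omega$.

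Call {\em gaps\/} the $N$ arcs into which $P$ cuts $\R C_2$. The conic starting from a point of $P$ must cross the oval around this point before any other component. So the following holds for every smooth matrix of $\Omega$ whose determinant has simple real roots.

\begin{description}
\item[$(*)$] {\em Each gap contains a jump of the profile. When one leaves a maximum, in either direction, the profile first goes down. When one leaves a minimum, it first goes up.}
\end{description}

By a small perturbation, $(*)$ holds for all the matrices of $\Omega$ whose determinant has simple real roots, smooth or not.

\begin{lemma}
The maxima and the minima alternate along $C_2$, so $N$ is even. The set $\Omega$ contains a maximal diagonal matrix whose profile is monotone on each gap.
\end{lemma}

{\em Proof\/}
Take a maximal diagonal matrix in $\Omega$. Any entry may be replaced by another quadratic polynomial with the same signs on $P$, since the segment joining the two matrices lies in $\HH_P$. Call an entry {\em idle\/} if its two roots lie in the same gap, and replace each idle entry by $\pm(1 + t^2)$.

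The roots that remain in a gap belong to distinct entries. They can be moved independently, so any of them can be placed first, or last. By $(*)$, the jumps in a gap all have the same direction, and the gap joins a maximum to a minimum.

Assume that there is an idle entry, say positive on $P$. Replace it by $(t-a)(t-b)$, with $a$ and $b$ between a minimum and the next jump. Then the profile first goes down on leaving this minimum, which contradicts $(*)$. A negative entry is excluded in the same way with a maximum. So there was no idle entry. $\Box$

\medskip
{\em Proof of Theorem 2\/}
Choose five points, no three of them collinear, inside five given empty ovals. They lie on a non-singular conic. If there were no other vanishing oval, Lemma 8 would apply with $N = 5$, which is odd. This proves the first statement.

Assume now that a non-singular conic passes through the interiors of all the empty ovals, and choose one point of $P$ in each. By Theorem 3, for every smooth matrix of $\Omega$, each empty oval surrounds a point of $P$. We shall find a matrix for which this fails.

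By Lemma 8, $N$ is even, so $N \geq 6$. Let $\sigma$ be the profile given by that lemma. As $A$ is not hyperbolic, $|\sigma| \leq m-2$ on $P$. Since $\sigma$ is monotone on the gaps, it can take the value $m-2$ only on the step of a maximum, and the value $2-m$ only on the step of a minimum. Call such steps {\em extreme\/}. On all other steps, $|\sigma| \leq m-4$.

Consider the functions $\rho : \R C_2 \to \{\pm 1\}$ with two properties: each jump of $\rho$ is a jump of $\sigma$ in the same direction, and $\rho$ has the sign of $\sigma$ on the extreme steps. Choosing one jump in each gap gives such a function with $N$ jumps. Let $\rho$ have at least eight jumps. The total variation of $\sigma$ is $4m < 8(2m-4)$, so some step of $\rho$ contains no extreme step of $\sigma$. Changing the sign of $\rho$ there removes two jumps. Hence we may assume that $\rho$ has exactly six jumps $t_1 < \dots < t_6$.

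The function $\sigma - \rho$ satisfies the conditions of Lemma 7 with $k = m-3$. The function $\rho$ is the profile of the three entries
\[ \ell_i = (-1)^{i+1}\rho(\infty)\,(t - t_i)(t - t_{i+3}), \qquad i = 1, 2, 3. \]
Together, these give a maximal diagonal matrix with profile $\sigma$. It lies in $\Omega$ by Lemma 6. Move its lines slightly, so that no three are concurrent.

The chords $\ell_1, \ell_2, \ell_3$ cross pairwise inside $C_2$. They cut the disc into a central triangle and six outer regions. On the outer regions, the sum of the signs of $\ell_1, \ell_2, \ell_3$ is alternately $1$ and $-1$. The triangle shares its sides with three alternate outer regions, so it is coherent. By Lemma 1, a nearby smooth matrix has an empty oval lying inside $C_2$. This oval surrounds no point of $P$, which is a contradiction. $\Box$

\section{Curves with four nests}

Let $P = \{p_1, p_2, p_3, p_4\}$, no three of these points being collinear. Choose vectors $P_i \in \R^3$ above the $p_i$, with $\sum P_i = 0$. The values $M(P_i)$ identify $\HH$ with the space of quadruples of Hermitian matrices with sum zero.

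For a quadruple of integers $n$, let $\Omega(n)$ be the set of $M \in \HH_P$ such that $M(P_i)$ has $n_i$ negative eigenvalues for each $i$. By Lemma 3, the non-empty sets $\Omega(n)$ are the components of $\HH_P$.

\subsection{The models}

\begin{lemma}
Let $n$ be a partition of $m$ into four parts. Then $\Omega(n)$ contains a smooth matrix whose curve is dividing and has real scheme $S(n)$. This scheme has four empty ovals, and together with $m$ it determines $n$.
\end{lemma}

{\em Proof\/}
Let $L_i$ be the linear form equal to $-3$ at $P_i$ and to $1$ at the other $P_j$. Take a diagonal matrix with $n_i$ entries close to $L_i$ for each $i$, no three lines being concurrent. It lies in $\Omega(n)$. We arrange that the lines close to $L_i = 0$ cross each other in a small disc, away from the other lines. By Lemma 1, a nearby smooth matrix defines a dividing curve $A$, which is the oriented smoothing.

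In each small disc, the smoothing gives parallel arcs. So $\tilde A$ is the oriented smoothing of four bands of $n_1, \dots, n_4$ parallel circles. Let $\chi(u) = \max(-1, \min(u, 1))$, and consider on the unit sphere
\[ f = \sum_i n_i \, \chi(L_i/\delta), \]
with $\delta > 0$ small. Then $\tilde A$ is isotopic, equivariantly for the antipodal map, to the union of the level sets $f = c$, where $c$ runs over the integers congruent to $m+1$ modulo 2.

Outside of the bands, $f$ is constant on each of fourteen cells. It equals $m - 2n_i$ on the triangle containing $P_i$, and $2n_i - m$ on the opposite triangle. It equals $m - 2n_i - 2n_j$ on the quadrangle lying between the triangles of $P_i$ and $P_j$. Put
\[ e = n_4, \qquad h = m - 2e, \qquad s_i = m - 2n_i - 2e \quad (i = 1, 2, 3). \]
The range of $f$ is $[-h, h]$. Let $c$ be one of our levels, with $|c| < h$.

The components of $\{f > c\}$ are those of the graph which has a vertex $i$ when $m - 2n_i > c$, and an edge $ij$ when $m - 2n_i - 2n_j > c$. Since $n_4$ is the least part, a vertex $i \leq 3$ that lies on some edge lies on the edge $i4$. Thus $\{f > c\}$ has a main component containing $P_4$. Its other components are discs around those $P_i$, $i \leq 3$, for which $s_i < c < s_i + 2e$, and each of these discs contains only one cell. As $f$ is odd, $\{f < c\}$ has the symmetric description.

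On a sphere, the number of disjoint circles is one less than the number of regions. So the level $f = c$ consists of the boundaries of these discs and of exactly one more circle, which separates $P_4$ from $-P_4$. The $h$ circles of the latter kind project to a nest of depth $\lfloor h/2 \rfloor$, and to $\J$ if $m$ is odd. Around $P_i$, $i \leq 3$, there are $e$ nested circles. They lie between the separating circles of levels $s_i - 1$ and $s_i + 1$. So they project to a nest lying inside $\lfloor |s_i|/2 \rfloor$ central ovals. This is the scheme $S(n)$.

One has $s_3 \geq s_2 \geq |s_1|$ and $s_1 + s_2 + s_3 = m - 4e$. The number of central ovals that surround none of the three other nests is $n_3 \geq e$. Hence there are four empty ovals. For each of them, count the ovals that contain it, itself included, and contain no other empty oval. The least of these four numbers is $e$. When it is attained by the central nest too, that nest is interchangeable with the third one. The positions of the three other nests and the parity of $m$ give the $|s_i|$. The two largest are $s_3$ and $s_2$, and the sum gives $s_1$. Thus $n$ is determined. $\Box$

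\subsection{Proof of Theorem 1}

\begin{lemma}
Let $M \in \Omega(n)$ be adapted. Assume that $A_M$ is not hyperbolic, and that each of its empty ovals surrounds a point of $P$. Then, after replacing $M$ by $-M$ if necessary, all the $n_i$ are positive and $\sum n_i = m$.
\end{lemma}

{\em Proof\/}
No $M(P_i)$ is definite, so $1 \leq n_i \leq m-1$. Changing the sign of $M$, we may assume that $\sum n_i \leq 2m$. The form $M(P_i)$ is positive definite on a subspace of codimension $n_i$. As the four forms have sum zero, these subspaces have no common non-zero vector. Hence $\sum n_i \geq m$.

By Theorem 3, for every smooth matrix of $\Omega(n)$, each empty oval surrounds a point of $P$. We show that this fails if $\sum n_i > m$. We denote a linear form by its four values at the $P_i$. Every non-constant quadruple of signs is realized by some form.

\begin{enumerate}
\item
Let $\sum n_i = m+1$. Take the three forms
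\[ (2, 2, -2, -2), \quad (-3, 1, 1, 1), \quad (1, -3, 1, 1), \]
together with $n_i - 1$ copies of $L_i$ for each $i$. This is a diagonal matrix of $\Omega(n)$. The first three forms have sum zero, and their common zero is not in $P$. After a generic small change of the entries, they bound a small coherent triangle away from $P$. Lemma 1 gives the required empty oval.

\item
Let $\sum n_i \geq m+2$. The numbers $n_i - 1$ lie between $0$ and $m-2$, and their sum lies between $m-2$ and $2(m-2)$. In a table of signs with $m-2$ rows, put $n_i - 1$ minus signs in the $i$-th column, running cyclically through the rows. Each row gets one or two minus signs. So the rows are the signs of the entries of a diagonal matrix $D$ of size $m-2$.

Choose a real point outside of $P$ and of the lines of $D$, and coordinates in which it is $(1:0:0)$. For small $\varepsilon > 0$, the matrix
\[ D \oplus \begin{pmatrix} \varepsilon x_0 & x_1 + ix_2 \\ x_1 - ix_2 & \varepsilon x_0 \end{pmatrix} \]
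lies in $\Omega(n)$. Its curve has a small empty oval $x_1^2 + x_2^2 = \varepsilon^2x_0^2$, which surrounds no point of $P$. This oval persists for nearby smooth matrices. $\Box$
\end{enumerate}

{\em Proof of Theorem 1\/}
Let $A$ be dividing and not hyperbolic, with at most five empty ovals. By Theorem 2, it has at most four. Choose $P$ outside of $\R A$, with a point inside each empty oval. By Lemmas 2 and 10, after renumbering the points, $A = A_M$ for an adapted matrix $M \in \Omega(n)$, where $n$ is a partition of $m$ into four parts.

The set $\Omega(n)$ is connected. By Theorem 3, $A$ is rigidly isotopic to the curve of Lemma 9, so its real scheme is $S(n)$. The group $PGL_3(\R)$ is connected and acts transitively on the ordered quadruples $P$. Hence the rigid isotopy class of $A$ depends only on $n$. By Lemma 9, every partition occurs, and distinct partitions give distinct real schemes. $\Box$

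\subsection{More on totally real pencils}

\begin{proposition}
A non-singular real curve has a totally real pencil of conics, with no base point on the curve, if and only if it is dividing and has at most four empty ovals. Such a curve is determined up to rigid isotopy by its degree and its real scheme.
\end{proposition}

{\em Proof\/}
Such a pencil defines a map $\C A \to \C P^1$ for which the preimage of $\R P^1$ is $\R A$. So $A$ is dividing, and each oval is an unramified covering of $\R P^1$. This covering cannot extend to a disc. Hence each empty oval surrounds one of the base points, of which there are at most four.

Conversely, let $A$ be dividing with at most four empty ovals. Then $A = A_M$ with $M \in \Omega(n)$ and $\sum n_i = m$, for a suitable $P$. Indeed, this follows from the proof of Lemma 10 unless $M$ is definite at some point. In that case, take $P_1, P_2, P_3$ in the cone where $M$ is positive definite, so that $n = (0,0,0,m)$.

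Consider a non-singular real conic through $P$, and number the $p_i$ in their cyclic order on it. The linear relation between four vectors $x(t_i)$ has alternating signs. So, up to a common sign, the profile takes the values $(-1)^i(m - 2n_i)$ at the $p_i$. Its total variation is at least $2\sum (m - 2n_i) = 4m$. The conic therefore cuts $A$ at $2m$ real points. By continuity, the singular members of the pencil also cut $\C A$ only at real points.

The last statement follows from Theorem 1 and Nuij's theorem. $\Box$

\medskip
For example, let a curve of degree $4e$ consist of four nests of depth $e$ lying outside each other. The conics through four points chosen in the innermost ovals form a totally real pencil \cite{ro}, \cite{ga}. By Proposition 1, these curves form a single rigid isotopy class for every $e$.

\begin{thebibliography}{99}
\bibitem{be} A. Beauville, {\em Determinantal hypersurfaces}, Michigan Math. J. 48 (2000), 39--64.
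\bibitem{dik} A. Degtyarev, I. Itenberg, V. Kharlamov, {\em On the number of components of a complete intersection of real quadrics}, Progr. Math. 296 (2012), 81--107.
\bibitem{fi} T. Fiedler, {\em Pencils of lines and the topology of real algebraic curves}, Math. USSR Izv. 21 (1983), 161--170.
\bibitem{flt1} S. Fiedler-Le Touz\'e, {\em $M$-curves of degree 9 with three nests}, arXiv:0806.4446.
\bibitem{flt2} S. Fiedler-Le Touz\'e, {\em Totally real pencils of cubics with respect to sextics}, arXiv:1303.4341.
\bibitem{flt3} S. Fiedler-Le Touz\'e, {\em Korchagin's third conjecture}, arXiv:1611.07815.
\bibitem{fu} W. Fulton, {\em Eigenvalues, invariant factors, highest weights, and Schubert calculus}, Bull. Amer. Math. Soc. 37 (2000), 209--249.
\bibitem{ga} A. Gabard, {\em Ahlfors circle maps and total reality: from Riemann to Rohlin}, arXiv:1211.3680.
\bibitem{glr} I. Gohberg, P. Lancaster, L. Rodman, {\em Matrix polynomials}, Academic Press, 1982.
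\bibitem{ki} F. Kirwan, {\em Convexity properties of the moment mapping, III}, Invent. Math. 77 (1984), 547--552.
\bibitem{kl} A. Klyachko, {\em Stable bundles, representation theory and Hermitian operators}, Selecta Math. 4 (1998), 419--445.
\bibitem{lmtw} E. Lerman, E. Meinrenken, S. Tolman, C. Woodward, {\em Non-abelian convexity by symplectic cuts}, Topology 37 (1998), 245--259.
\bibitem{ma} A. Marin, {\em Quelques remarques sur les courbes alg\'ebriques planes r\'eelles}, Publ. Math. Univ. Paris VII 9 (1980), 51--68.
\bibitem{ni} V. V. Nikulin, {\em Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980), 103--167.
\bibitem{nu} W. Nuij, {\em A note on hyperbolic polynomials}, Math. Scand. 23 (1968), 69--72.
\bibitem{or} S. Yu. Orevkov, {\em Algebraically unrealizable complex orientations of plane real pseudoholomorphic curves}, Geom. Funct. Anal. 31 (2021), 930--947.
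\bibitem{ro} V. A. Rokhlin, {\em Complex topological characteristics of real algebraic curves}, Russian Math. Surveys 33:5 (1978), 85--98.
\bibitem{vin} V. Vinnikov, {\em Self-adjoint determinantal representations of real plane curves}, Math. Ann. 296 (1993), 453--479.
\bibitem{vi} O. Ya. Viro, {\em Progress in the topology of real algebraic varieties over the last six years}, Russian Math. Surveys 41:3 (1986), 55--82.
\end{thebibliography}

\end{document}
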